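# The exact minimum number of cliques in graphs of given order and size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly the minimum number of $r$-cliques in a large graph of given order and size, for every $r$ and every edge density bounded away from 1. We also determine all extremal graphs. In this range this proves the 1975 conjecture of Lovász and Simonovits and its structural form due to X. Liu and Pikhurko. Such a result was previously known only for triangles.

## 1. Introduction

An *$(n,e)$-graph* has $n$ vertices and $e$ edges. Let $K_r(G)$ be the number of $r$-cliques of $G$, and let $g_r(n,e)$ be its minimum over all $(n,e)$-graphs. A graph attaining the minimum is *extremal*. Let $t_k(n)$ be the number of edges of the Turán graph $T_k(n)$.

Determining $g_r$ is the Erdős–Rademacher problem, the original supersaturation problem. In the notation of Ma and Yuan [MY], it asks for $h_{K_r}(n,q)=g_r(n,t_{r-1}(n)+q)$.

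### The conjectured answer

Define $k$ by $t_k(n)<e\le t_{k+1}(n)$. (This is one less than the $k$ of [LPS, LP].) Write $\sigma_j$ for the $j$th elementary symmetric polynomial, with $\sigma_0=1$.

Let $s_0^*$ be the least positive integer $x$ with $x(n-x)+t_k(n-x)\ge e$. Let $s_1^*\le\dots\le s_k^*$ be the part sizes of $T_k(n-s_0^*)$, and put $m^*=\sigma_2(s^*)-e$. Then $0\le m^*\le s_1^*-s_0^*$. Obtain $H^*(n,e)$ from the complete multipartite graph with part sizes $s_0^*,\dots,s_k^*$ by deleting $m^*$ edges between parts $0$ and $1$. Its number of $r$-cliques is
$$h_r^*(n,e)=\sigma_r(s_0^*,\dots,s_k^*)-m^*\sigma_{r-2}(s_2^*,\dots,s_k^*).$$

We need two families of $(n,e)$-graphs.

* $\mathcal H_1$ consists of the joins of $k-1$ independent sets and a triangle-free graph.
* $\mathcal H_2$ consists of the $(k+1)$-partite graphs with parts $V_0,\dots,V_k$, where $V_0$ is a smallest part, $V_1,\dots,V_k$ are pairwise completely joined, and each vertex of $V_0$ has non-neighbours in at most one of $V_1,\dots,V_k$.

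Let $\mathcal H_i^*$ be the set of graphs in $\mathcal H_i$ with exactly $h_3^*(n,e)$ triangles. Both sets are listed explicitly in [LPS, Section 1].

Lovász and Simonovits [LS1, LS2] conjectured that for $n\ge n_0(r)$ some extremal graph lies in $\mathcal H_1$. X. Liu and Pikhurko [LP] showed that this is equivalent to $g_r=h_r^*$. They conjectured further that for $r\ge4$, large $n$ and $e>t_{r-1}(n)$, the extremal graphs are exactly those in $\mathcal H_1^*\cup\mathcal H_2^*$.

### Previous results

* Lovász and Simonovits [LS2] proved their conjecture for $e\le t_k(n)+\alpha n^2$, where $\alpha=\alpha(r,k)>0$ is very small.
* Razborov [Ra] ($r=3$), Nikiforov [N] ($r=4$) and Reiher [Re] (all $r$) proved that $g_r=h_r^*+o(n^r)$. Recent extensions [MWZ, LLZ] are also asymptotic.
* Pikhurko and Razborov [PR] ($r=3$) and Kim, H. Liu, Pikhurko and Sharifzadeh [KLPS] (all $r$) described the extremal graphs up to $o(n^2)$ edges.
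* H. Liu, Pikhurko and Staden [LPS] solved the exact problem for $r=3$ and $e\le\binom n2-\varepsilon n^2$.

The exact problem for $r\ge4$ is described in [LP] as wide open.

### The new result

**Theorem 1.** *For every $\varepsilon>0$ there is $n_0$ such that, whenever $n\ge n_0$ and $1\le e\le\binom n2-\varepsilon n^2$,*
$$g_r(n,e)=h_r^*(n,e)\qquad\text{for every }r\ge3.$$
*If moreover $r\ge4$ and $e>t_{r-1}(n)$, then the extremal graphs are exactly those in $\mathcal H_1^*\cup\mathcal H_2^*$.*

Thus the single graph $H^*(n,e)$ minimises the number of cliques of every size simultaneously. The proof includes $r=3$, where it is much shorter than that of [LPS]. We do not treat edge densities tending to 1, where the conjecture remains open even for triangles.

From [LPS] we take the choice of a worst counterexample and the comparison of edges with non-edges. The bookkeeping of missing and inner edges goes back to [LS2]. The main new ingredients are a direct clique count, which replaces the graph transformations of [LPS], and the merging inequality of Section 6.

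## 2. Preliminaries

From now on $r\ge3$ and $k\ge r-1$, and we write $h^*=h_r^*(n,e)$. We use three published results.

**Theorem A** ([LP, Theorem 1.1 and Proposition 1.2]). *Every $G\in\mathcal H_1$ has $K_r(G)\ge h^*$. For $r\ge4$, equality holds exactly when $G\in\mathcal H_1^*$, and every graph in $\mathcal H_2^*$ also has exactly $h^*$ copies of $K_r$.*

**Theorem B** ([LS2], as stated in [LPS, Section 1]). *There is $\alpha=\alpha(r,k)>0$ such that, for large $n$ and $t_k(n)<e\le t_k(n)+\alpha n^2$, some extremal graph lies in $\mathcal H_1\cup\mathcal H_2$. If $r\ge4$, all of them do.*

**Theorem C** ([PR] for $r=3$, and [KLPS, Theorem 1.2]). *Fix constants $\hat a\ge\hat b>0$ with $k\hat a+\hat b=1$, and put $a=\hat an$ and $b=\hat bn$. Let $G$ run through extremal graphs with $n\to\infty$ and $e=\binom k2a^2+kab+o(n^2)$. Then $G$ differs in $o(n^2)$ pairs from a graph $H$ that is the join of independent sets $X_1,\dots,X_{k-1}$, each of size $a+o(n)$, and a triangle-free graph $H[Y]$ with $a+b+o(n)$ vertices and $ab+o(n^2)$ edges.*

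### Comparison values

Let $s=(s_0,\dots,s_k)$ be a vector of nonnegative integers with sum $n$. Superscripts denote deleted entries, so $s^{ij}$ is $s$ without $s_i$ and $s_j$. Put $m=\sigma_2(s)-e$ and
$$\theta_{ij}=\sigma_{r-2}(s^{ij}),\qquad L_{ij}(s)=\sigma_r(s)-m\theta_{ij}.$$
For distinct $i,j,l$ we have
$$\theta_{ij}-\theta_{il}=(s_l-s_j)\,\sigma_{r-3}(s^{ijl}).\tag{1}$$

Suppose $m\ge0$. Since $\sigma_2(s)-s_is_j\le t_k(n)<e$, we have $m<s_is_j$. In particular all entries of $s$ are positive. Take the complete multipartite graph with sizes $s$ and delete $m$ edges between parts $i$ and $j$. This gives a member of $\mathcal H_1$ with $L_{ij}(s)$ copies of $K_r$. Hence
$$L_{ij}(s)\ge h^*\qquad\text{whenever }\sigma_2(s)\ge e.\tag{2}$$

The value $L_{ij}(s)$ depends on $s_i,s_j$ only through their sum, because the terms containing $s_is_j$ cancel. For an integer $0\le p\le s_0$, apply (1) and (2) to $L_{02}(s_0-p,s_1+p,s_2,\dots,s_k)$. We obtain
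$$L_{01}(s)-h^*\ge\tilde m\,(s_1+p-s_2)\,\sigma_{r-3}(s^{012})\quad\text{if }\ \tilde m:=m-p(s_1-s_0+p)\ge0.\tag{3}$$

### Counting relative to a partition

Let $V_0,\dots,V_k$ partition $V(G)$, with sizes $s$. We use the following terms.

* An edge inside a part is *inner*.
* A non-edge between different parts is *missing*. Let $M$ be the set of missing pairs, and $M_{ij}$ the set of those between $V_i$ and $V_j$.
* A set is *transversal* if it has at most one vertex in each part.
* A *fork* consists of two missing pairs $vx,vy$ with $v,x,y$ in three different parts.

Write $x_+=\max(x,0)$, and let $p(Q)$ be the number of missing pairs inside $Q$. The number of transversal $r$-cliques is exactly
$$\sigma_r(s)-\sum_{i<j}|M_{ij}|\theta_{ij}+\sum_Q(p(Q)-1)_+,\tag{4}$$
where $Q$ ranges over all transversal $r$-sets.

**Lemma 2.** *Every $(k+1)$-partite $(n,e)$-graph $G$ has $K_r(G)\ge h^*$. If equality holds, then $G\in\mathcal H_2$, and some $G'\in\mathcal H_1$ has $K_j(G')=K_j(G)$ for all $j$.*

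*Proof.* Order the parts so that $s_0\le\dots\le s_k$. Here $m=|M|$. By (1), for $i<j$ we have $\theta_{ij}\le\theta_{01}$, with equality only if $(s_i,s_j)=(s_0,s_1)$. So (4) and (2) give $K_r(G)\ge L_{01}(s)\ge h^*$.

Suppose equality holds. Then there is no fork, since a fork extends to a transversal $r$-set. Also $(s_i,s_j)=(s_0,s_1)$ whenever $i<j$ and $M_{ij}\ne\emptyset$.

If some missing pair avoids $V_0$, it follows that $s_0=s_1=s_2$. Then (3) with $p=1$ forces $m=1$, and we can relabel equal parts so that the missing pair meets $V_0$. We may therefore assume that every missing pair joins $V_0$ to a part of size $s_1$.

As there are no forks, $G\in\mathcal H_2$, and no transversal set contains two missing pairs. Thus $K_j(G)=\sigma_j(s)-m\sigma_{j-2}(s^{01})$ for all $j\ge2$. The graph used to prove (2) for the pair $01$ has the same counts. ∎

**Lemma 3.** *Suppose an extremal graph $G$ is the join of $k-1$ nonempty independent sets and a graph with $y$ vertices and at most $y^2/4$ edges. Then $G\in\mathcal H_1$.*

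*Proof.* If the last graph contained a triangle, replacing it by a bipartite graph of the same order and size would strictly decrease $K_r$. ∎

### Reduction to a worst value of $e$

**Proposition 4.** *Fix $r\ge3$, $k\ge r-1$ and $\alpha>0$, and let $n$ be large. Suppose that $e$ maximises $h_r^*(n,\cdot)-g_r(n,\cdot)$ on $(t_k(n),t_{k+1}(n)]$, and that $e\ge t_k(n)+\alpha n^2$. Then every extremal $(n,e)$-graph lies in $\mathcal H_1\cup\mathcal H_2$.*

*Proof of Theorem 1 from Proposition 4.* The bound on $e$ gives $k<1/(2\varepsilon)$. If $r\ge k+2$, then $g_r=h_r^*=0$. This leaves finitely many pairs $(r,k)$. Fix one, and take $\alpha$ from Theorem B.

At a maximiser of $h_r^*-g_r$, either Theorem B or Proposition 4 gives an extremal graph in $\mathcal H_1\cup\mathcal H_2$. By Theorem A and Lemma 2, this graph has at least $h^*$ copies of $K_r$. Since always $g_r\le h_r^*$, we get $g_r=h_r^*$ on the whole interval.

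Now every $e$ in the interval is a maximiser. So for $r\ge4$ every extremal graph $G$ lies in $\mathcal H_1\cup\mathcal H_2$. If $G\in\mathcal H_1$, then $G\in\mathcal H_1^*$ by Theorem A. If $G\in\mathcal H_2$, then the graph $G'$ of Lemma 2 lies in $\mathcal H_1^*$, so $K_3(G)=h_3^*(n,e)$ and $G\in\mathcal H_2^*$. The converse inclusion follows from Theorem A. ∎

The rest of the paper proves Proposition 4.

## 3. Conditions on pairs and neighbourhoods

Suppose Proposition 4 fails for a sequence of extremal graphs $G$ with $n\to\infty$. Note that $K_r(G)\le h^*$. Pass to a subsequence on which $2e/n^2$ converges. The limit lies in $(1-\frac1k,1-\frac1{k+1}]$, so Theorem C supplies $a\ge b=\Omega(n)$ and a graph $H$.

Put $X=X_1\cup\dots\cup X_{k-1}$. Let $\Delta$ be the maximum degree of $H[Y]$. We may assume that $\Delta/n$ converges. All asymptotic estimates below are uniform over vertices and vertex sets. Implicit constants may depend on $r$, $k$ and the limits just fixed.

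The neighbourhood $N(v)$ is always taken in $G$. All but $o(n)$ vertices are *typical*, meaning that their neighbourhoods in $G$ and $H$ differ in $o(n)$ vertices. For every set $S$ and fixed $j$, we have $K_j(G[S])=K_j(H[S])+o(n^j)$.

Put
$$\theta=\binom{k-1}{r-2}a^{r-2}=\Theta(n^{r-2}),\qquad\mu=\binom{k-2}{r-3}a^{r-3}=\Theta(n^{r-3}).$$
We often use the identity
$$\sigma_{r-2}(\underbrace{a,\dots,a}_{k-2},x)=\theta-\mu(a-x).\tag{5}$$
In asymptotic clique counts, $H[Y]$ behaves like two completely joined independent sets of sizes $a$ and $b$.

The definition of $h_r^*$ gives
$$h_r^*(n,e)-h_r^*(n,e-1)=\sigma_{r-2}(s_2^*,\dots,s_k^*).$$
Indeed, if $m^*<s_1^*-s_0^*$, then passing to $e-1$ only increases $m^*$ by one. Otherwise it replaces $(s_0^*,s_1^*,m^*)$ by $(s_0^*-1,s_1^*+1,0)$, up to reordering, which has the same effect on the count.

For all edge numbers $e-O(n)$ we have $s_i^*=a+o(n)$ for $i\ge1$. By the choice of $e$, every $(n,e')$-graph $G'$ with $0\le e-e'=O(n)$ therefore satisfies
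$$K_r(G)-K_r(G')\le h_r^*(n,e)-h_r^*(n,e')=(e-e')\bigl(\theta+o(n^{r-2})\bigr).\tag{6}$$

For a pair $uv$, let $\kappa(uv)=K_{r-2}(G[N(u)\cap N(v)])$.

**Lemma 5.** *Every edge of $G$ has $\kappa\le\theta+o(n^{r-2})$. Every non-edge has $\kappa\ge\theta-o(n^{r-2})$.*

*Proof.* For the first claim, delete the edge and apply (6).

Some edge $xy$ of $G[Y]$ has typical ends, and so $\kappa(xy)\ge\theta-o(n^{r-2})$. Replacing $xy$ by a non-edge $uv$ increases $K_r$ by at most $\kappa(uv)-\kappa(xy)$. This quantity is nonnegative because $G$ is extremal. ∎

Let $W_k$ be the neighbourhood in $H[Y]$ of a vertex of degree $\Delta$, and let $W_0=Y\setminus W_k$. Since $W_k$ is independent in $H$,
$$ab+o(n^2)=e(H[Y])\le\Delta(|Y|-\Delta)-e(H[W_0]).\tag{7}$$
In particular $b-o(n)\le\Delta\le a+o(n)$.

For $S\subseteq V(G)$, put $f=e(H[S\cap Y])$ and $\tau=|Y\setminus S|$. Counting the edges of $H[Y]$ gives
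$$f+\Delta\tau\ge ab-o(n^2).\tag{8}$$
Define
$$\Lambda(S)=K_{r-1}(H[S])-K_{r-1}(H[X])-\theta(|S|-|X|).$$
Suppose that $S$ is disjoint from $J$ of the sets $X_i$ and contains the others. Then, up to errors $o(n^{r-1})$,
$$\begin{aligned}
\Lambda(S)&\ge\mu f&&\text{if }J=0,\\
\Lambda(S)&=\mu(f+a\tau-ab)&&\text{if }J=1,\\
\Lambda(S)&\ge\mu(f+a\tau-ab)+\mu a(a-b)&&\text{if }J\ge2.
\end{aligned}\tag{9}$$
Here is the verification.

* For $J=0$, the value is $\binom{k-1}{r-3}a^{r-3}f$.
* For $J=1$, we have $|S|-|X|=b-\tau+o(n)$, and the two clique counts differ by $(\theta-\mu a)(b-\tau)+\mu f$.
* Once one $X_i$ is omitted, (5) shows that each vertex of another $X_j$ lies in at most $\theta-\mu(a-b)+o(n^{r-2})$ of the $(r-1)$-cliques. So omitting $X_j$ as well increases $\Lambda$ by at least $\mu a(a-b)$.

By (8), all right-hand sides in (9) are at least $-o(n^{r-1})$.

**Lemma 6.** *Every vertex $v$ satisfies $\Lambda(N(v))\le o(n^{r-1})$.*

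*Proof.* Let $P$ consist of $v$ and $\lceil n/b\rceil+1$ other vertices of $X_1$, all typical. So $|P|=O(1)$. Form $G'$ by deleting all edges meeting $P$ and then joining $P$ completely to $X\setminus P$. Then
$$e-e(G')=\sum_{u\in P}(|N(u)|-|X|)+O(1).$$
This is positive, since each $u\ne v$ contributes $b+o(n)$. Only $O(n^{r-2})$ of the $r$-cliques contain two vertices of $P$, so (6) yields $\sum_{u\in P}\Lambda(N(u))\le o(n^{r-1})$.

For $u\ne v$, the set $N(u)$ differs from $V(G)\setminus X_1$ in $o(n)$ vertices. Hence $\Lambda(N(u))=o(n^{r-1})$ by (9), and the claim follows. ∎

## 4. The case $\Delta\le a-\Omega(n)$

Here $b<a$, by (7). Fix a vertex $v$, let $S=N(v)$, and put $\pi_i=|X_i\setminus S|/|X_i|$.

Round $S$ at random: keep $S\cap Y$, and independently for each $i$ omit all of $X_i$ with probability $\pi_i$, including all of it otherwise. The function $\Lambda$ is affine in each $|S\cap X_i|$, so the rounding preserves its expectation. Lemma 6, (8) and (9) give
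$$\mathbb P(J=0)\,f+\mathbb P(J\ge1)\,(a-\Delta)\tau+\mathbb P(J\ge2)\,a(a-b)=o(n^2).$$

* Suppose $f\ge ab/3$. Then $\mathbb P(J=1)=1-o(1)$ and $\tau=o(n)$. So $N(v)$ differs in $o(n)$ vertices from $V(G)\setminus X_i$ for some $i$. Put $v$ in $X_i'$.
* Suppose $f<ab/3$. Then $\tau=\Omega(n)$ by (8). So all $\pi_i$ are $o(1)$, and $f=o(n^2)$. Now (8) gives $\tau\ge b+\Omega(n)$, that is, $|N(v)\cap Y|\le a-\Omega(n)$. Put $v$ in $Y'$.

Typical vertices stay in their original classes. By (5), up to errors $o(n^{r-2})$:

* $\kappa(uv)=\theta-\mu(a-b)$ for $u\in X_i'$ and $v\in X_j'$ with $i\ne j$;
* $\kappa(uv)=\theta-\mu(a-|N(v)\cap Y|)$ for $u\in X_i'$ and $v\in Y'$;
* $\kappa(uv)\ge\theta+\mu b$ for $u,v\in X_i'$.

By Lemma 5, pairs of the first two kinds are edges and pairs of the third kind are not. Also $G[Y']$ has $ab+o(n^2)<|Y'|^2/4$ edges. Lemma 3 gives $G\in\mathcal H_1$, a contradiction.

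## 5. Graphs close to a complete multipartite graph

We may now assume that $\Delta=a+o(n)$. Put $W_i=X_i$ for $1\le i<k$. By (7), after changing $o(n^2)$ pairs we may take $H$ to be complete multipartite with parts $W_0,\dots,W_k$. Here $|W_0|=b+o(n)$, and $|W_i|=a+o(n)$ for $i\ge1$.

**Lemma 7.** *Every vertex $v$ has $o(n)$ neighbours in some $W_i$. Moreover:*

1. *if $b<a$, then $v$ has $o(n)$ non-neighbours in all but at most one of $W_1,\dots,W_k$;*
2. *if $b=a$, then $v$ has $o(n)$ non-neighbours in all but at most two of $W_0,\dots,W_k$.*

*Proof.* Put $\pi_i=|W_i\setminus N(v)|/|W_i|$. Round $N(v)$ as in Section 4, now on all $k+1$ parts, and let $I$ be the random set of omitted indices.

By (9), every outcome has $\Lambda\ge-o(n^{r-1})$. If $I=\emptyset$, then $\Lambda=\Omega(n^{r-1})$. If $I\supseteq\{1,k\}$, then $\Lambda\ge\mu a(\tau-b)-o(n^{r-1})$, which is $\Omega(n^{r-1})$ when $b<a$ or $0\in I$.

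By Lemma 6, the outcomes with $\Lambda=\Omega(n^{r-1})$ have probability $o(1)$. Thus $\prod_i(1-\pi_i)=o(1)$, which gives the first claim. Parts of asymptotically equal size are interchangeable. So if $b<a$, then $\pi_i\pi_j=o(1)$ for all distinct $i,j\ge1$. If $b=a$, then $\pi_i\pi_j\pi_l=o(1)$ for all distinct $i,j,l$. ∎

In each remaining case we choose a partition $V_0,\dots,V_k$ with $|V_i\triangle W_i|=o(n)$. Then $|M|=o(n^2)$. There is at least one inner edge, since otherwise $G\in\mathcal H_2$ by Lemma 2.

For a vertex $v$, let $V_{j(v)}$ be a part other than its own in which it has the most non-neighbours. Let $\delta(v)$ be their number, and let $\delta'(v)$ be the number of other missing pairs at $v$. For an inner edge $uv$, let $\kappa^*(uv)$ be the number of $r$-cliques whose only inner edge is $uv$.

There are at least $\sum_v\delta(v)\delta'(v)$ forks. Each lies in $\Omega(n^{r-3})$ transversal $r$-sets, and each such set contains $O(1)$ forks. So (4) gives, for some constant $c>0$,
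$$K_r(G)\ge\sigma_r(s)-\sum_{i<j}|M_{ij}|\theta_{ij}+cn^{r-3}\sum_v\delta(v)\delta'(v)+\sum_{uv\text{ inner}}\kappa^*(uv).\tag{10}$$

### The case $b=a$

Put each vertex $v$ in a part $V_i$ for which $|N(v)\cap W_i|$ is least. Typical vertices do not move. By Lemma 7, every vertex lies in $o(n)$ inner edges and has $\delta'(v)=o(n)$. Relabel the parts so that $s_0\le\dots\le s_k$.

An inner edge $uv$ satisfies
$$\kappa(uv)\ge\binom k{r-2}a^{r-2}-n^{r-3}(\delta(u)+\delta(v))-o(n^{r-2}),$$
and the first term is at least $\theta+\mu a$. By Lemma 5 there is a constant $c_0>0$ such that every inner edge has an end $u$ with $\delta(u)\ge c_0n$. Call such a vertex *heavy*.

A heavy vertex $u\in V_i$ has *class* $\{i,j(u)\}$. Assign each inner edge to one heavy end, and give it the class of that end. There are $O(|M_{ij}|/n)$ heavy vertices of class $ij$, and hence $o(|M_{ij}|)$ inner edges of that class. Let $m_{ij}$ be $|M_{ij}|$ minus the number of these edges. Then
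$$m_{ij}=(1-o(1))|M_{ij}|,\qquad\sum_{i<j}m_{ij}=\sigma_2(s)-e=m.$$
We have $m=o(n^2)$. Also $m=\Omega(n)$, because a heavy vertex exists. Put $m'=m-m_{01}$.

Let $uv$ be assigned to $u$, of class $ij$. Let $z(v)$ be the number of non-neighbours of $v$ outside $V_i\cup V_j$. Counting transversal $(r-2)$-sets outside $V_i\cup V_j$ gives
$$\kappa^*(uv)\ge\theta_{ij}-n^{r-3}(\delta'(u)+z(v))-n^{r-4}|M\setminus M_{ij}|.$$
Sum this over the $o(n)$ edges assigned to $u$. Since $\sum_vz(v)\le|M\setminus M_{ij}|$, the total error is
$$o(n^{r-2})\,\delta'(u)+O(n^{r-3})(m-m_{ij}).$$
The first term is absorbed by the fork term of $u$ in (10), because $u$ is heavy. Summed over all heavy vertices, the second term is
$$O(n^{r-4})\sum_{i<j}m_{ij}(m-m_{ij})=O(n^{r-4}mm').$$

By (1), every pair $ij\ne01$ satisfies $\theta_{01}-\theta_{ij}\ge\theta_{01}-\theta_{02}\ge\frac\mu2(s_2-s_1)$. Hence, for some constant $C$,
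$$h^*\ge K_r(G)\ge L_{01}(s)+m'\Bigl(\frac\mu2(s_2-s_1)-Cn^{r-4}m\Bigr).$$

Suppose $m'>0$. Since $L_{01}(s)\ge h^*$, there is a constant $C'$ such that
$$s_2-s_1\le C'm/n,\qquad L_{01}(s)-h^*\le Cn^{r-4}m^2.$$
Apply (3) with $p=\lceil Dm/n\rceil$, where $D>C'$ is a constant. We have $p=O(m/n)$ and $s_1-s_0+p=o(n)$, so $\tilde m\ge m/2$. Thus
$$L_{01}(s)-h^*\ge\frac{(D-C')\mu m^2}{4n}.$$
For large $D$ this contradicts the upper bound.

So $m'=0$, and all missing pairs and inner edges lie in $V_0\cup V_1$. This set spans $s_0s_1-m$ edges. Lemma 3 gives $G\in\mathcal H_1$, a contradiction.

## 6. A merging inequality

It remains to treat $b<a$ with $H$ complete multipartite. The difficulty is that two vertices of the small part may have many non-neighbours in two different large parts. An edge between them can then lie in far fewer than $\theta$ cliques. We show that spreading the missing pairs over several large parts costs more than such edges save.

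Put $\omega=\lfloor a-b/2\rfloor$. For nonnegative arguments, define
$$\Psi(x)=\sum_{p=1}^\infty(x-p\omega)_+,\qquad\gamma(x,y)=\Psi(x+y)-\Psi(x)-\Psi(y),$$
$$\Gamma(m_1,\dots,m_k)=\Psi\Bigl(\sum_im_i\Bigr)-\sum_i\Psi(m_i).$$
The function $\Psi$ is convex, vanishes on $[0,\omega]$, and satisfies
$$\Psi(x+\omega)-\Psi(x)=x\qquad(x\ge0).\tag{11}$$
By convexity, $\gamma$ and $\Gamma$ are nonnegative and nondecreasing in each variable.

**Lemma 8.** *Let $s_0=b+o(n)$ and $s_i=a+o(n)$ for $i\ge1$. Let $m_1,\dots,m_k$ be nonnegative integers with sum $m=\sigma_2(s)-e=o(n^2)$. Then*
$$F:=\sigma_r(s)-\sum_{i=1}^km_i\theta_{0i}\ \ge\ h^*+(1-o(1))\,\mu\,\Gamma(m_1,\dots,m_k).$$

*Proof.* While at least two of the $m_i$ are positive, apply one of the following moves. Both preserve the relation $\sum_im_i=\sigma_2(s)-e$.

*Move A, used when some $m_i\ge\omega$.* Put $d=s_i-s_0+1$, and replace $(s_0,s_i,m_i)$ by $(s_0-1,s_i+1,m_i-d)$.

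*Move B, used when all $m_l<\omega$.* Choose $i\ne j$ with $m_i,m_j>0$ and $s_i\le s_j$. Transfer $\min(m_j,\omega-m_i)$ from $m_j$ to $m_i$.

The differences $s_i-s_0$ never decrease, so each Move A lowers $m$ by $\Omega(n)$. There are therefore $o(n)$ such moves. Consequently the sizes change by $o(n)$, we always have $d\le\omega$, and all $m_i$ stay nonnegative. Each Move B either makes some $m_j$ zero or enables Move A. So the process ends. At the end $\Gamma=0$, and $F=L_{0i}(s)\ge h^*$ for some $i$, by (2).

Let $\mu'=(1+o(1))\mu$ be the least value of $\sigma_{r-3}(s^{0ij})$ that occurs during the process. It suffices to show that $F-\mu'\Gamma$ never increases.

Move B leaves $\Gamma$ unchanged, since all $m_l$ remain at most $\omega$. It does not increase $F$, since $\theta_{0i}\ge\theta_{0j}$.

Move A leaves $\sigma_r(s)-m_i\theta_{0i}$ unchanged. For $j\ne i$ it increases $\theta_{0j}$ by $\sigma_{r-3}(s^{0ij})$. So $F$ drops by at least $\mu'(m-m_i)$. By (11), lowering $m_i$ by $\omega$ would lower $\Gamma$ by exactly $m-m_i$. Since $d\le\omega$, the actual drop in $\Gamma$ is at most $m-m_i$. ∎

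**Lemma 9.** *Let $Z_1,\dots,Z_k$ be disjoint finite sets with weights $x_v\ge0$ such that $\sum_{v\in Z_i}x_v\le m_i$ for each $i$. Then*
$$\Gamma(m_1,\dots,m_k)\ge\sum_{i<j}\gamma(m_i,m_j)\ge\sum_{i<j}\ \sum_{u\in Z_i,\,v\in Z_j}\gamma(x_u,x_v).$$
*Moreover, $\gamma(x,y)\ge x+y-\max(x,y,\omega)$.*

*Proof.* Rescale so that $\omega=1$. With braces denoting fractional parts, we have $2\Psi(x)=x^2-x+\{x\}(1-\{x\})$. It follows that $\gamma(x,y)=xy-\psi_y(x)$, where
$$\psi_y(x)=\min\bigl(\{x\}\{y\},\,(1-\{x\})(1-\{y\})\bigr).$$
Equivalently, $\psi_y(x)=\min_{p\in\mathbb Z}\rho(x-p)$, where $\rho(t)=\max(\{y\}t,(\{y\}-1)t)$. The function $\rho$ is subadditive, and hence so is $\psi_y$. Thus $\gamma$ is superadditive in each variable. Since
$$\Gamma=\sum_{j=2}^k\gamma(m_1+\dots+m_{j-1},m_j),$$
the first two inequalities follow.

For the last claim, assume $x\ge y$. If $x\le\omega$, then $\gamma(x,y)=(x+y-\omega)_+$. If $x\ge\omega$, then $\gamma(x,y)\ge\gamma(\omega,y)=y$ by (11). ∎

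## 7. The final case

Fix a constant $\xi>0$ with $\xi n<b/10$ and $4\xi n^{r-2}<\mu(a-b)$. For $1\le i\le k$, put
$$V_i=\{v:|N(v)\cap W_i|\le\xi n\}.$$
These sets are disjoint by Lemma 7. Let $V_0$ consist of the remaining vertices. Typical vertices do not move, so $|V_i\triangle W_i|=o(n)$ for all $i$, and (10) applies. By Lemma 7, every $v\in V_0$ satisfies
$$|N(v)\cap V_0|=o(n),\qquad\delta'(v)=o(n),\qquad\delta(v)\le a-\xi n+o(n).\tag{12}$$

**Step 1: the large parts are completely joined.** Let $u\in V_i$ and $v\in V_j$ with $1\le i<j$. They have at most $2\xi n$ common neighbours in $W_i\cup W_j$. By (5),
$$\kappa(uv)\le\theta-\mu(a-b)+2\xi n^{r-2}+o(n^{r-2}).$$
So $uv$ is an edge by Lemma 5. Hence every missing pair meets $V_0$.

**Step 2: inner edges in the large parts.** Let $uv$ be an edge inside $V_i$, where $i\ge1$. By Step 1, exactly $\theta_{0i}$ of the cliques counted by $\kappa^*(uv)$ avoid $V_0$. Let $q$ be the total number of the remaining cliques counted by $\kappa^*(uv)$, summed over all such edges and all $i\ge1$.

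We also have
$$\kappa(uv)\ge\theta+\mu|N(u)\cap N(v)\cap V_0|-o(n^{r-2}).$$
By Lemma 5, $u$ and $v$ have $o(n)$ common neighbours in $V_0$. So one of them belongs to
$$U_i=\{w\in V_i:w\text{ has at least }b/3\text{ non-neighbours in }V_0\}.$$
Each vertex of $V_i$ lies in at most $2\xi n$ inner edges. Therefore $e(G[V_i])\le2\xi n|U_i|$.

**Step 3: inner edges in the small part.** Let $uv$ be an edge inside $V_0$. Choose distinct $i,j\ge1$ with $\{j(u),j(v)\}\subseteq\{i,j\}$. The common neighbourhood of $u$ and $v$ contains all but $o(n)$ vertices of the other $k-2$ large parts. It also contains at least $2a-\delta(u)-\delta(v)-o(n)$ vertices of $V_i\cup V_j$. Counting only cliques with at most one vertex in $V_i\cup V_j$, we get from (5) that
$$\kappa^*(uv)\ge\theta-\mu(\delta(u)+\delta(v)-a)-o(n^{r-2}).\tag{13}$$
Lemma 5 now gives
$$\delta(u)+\delta(v)\ge a-o(n).\tag{14}$$

For $1\le i\le k$, put
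$$Z_i=\{w\in V_0:j(w)=i,\ \delta(w)\ge\xi n/2\}.$$
These sets have size $o(n)$, since $|M|=o(n^2)$. By (12) and (14), both ends of every edge inside $V_0$ lie in $\bigcup_iZ_i$.

Let $\mathcal C$ be the set of edges joining two different sets $Z_i$. For an edge $uv$ inside a single $Z_i$, counting cliques that avoid $V_i$ gives
$$\kappa^*(uv)\ge\theta_{0i}-n^{r-3}(\delta'(u)+\delta'(v)).\tag{15}$$

**Step 4: the count.** Give class $i$ to the edges inside $V_i$, the edges inside $Z_i$, and the edges from $Z_i$ to $Z_j$ with $j>i$. Every inner edge receives exactly one class. Let $m_i$ be $|M_{0i}|$ minus the number of edges of class $i$. Then $\sum_im_i=\sigma_2(s)-e$.

For $v\in\bigcup_iZ_i$, put $x_v=\delta(v)-|N(v)\cap V_0|$. By (12), $x_v=\delta(v)-o(n)>0$. Count first the pairs of $M_{0i}$ that meet $Z_i$, and then the remaining pairs that meet $U_i$. This gives
$$m_i\ge\sum_{v\in Z_i}x_v+|U_i|\Bigl(\frac b3-|Z_i|-2\xi n\Bigr)\ge\sum_{v\in Z_i}x_v+|U_i|.\tag{16}$$
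In particular $m_i\ge0$. If $m_i=0$, then $Z_i$ and $U_i$ are empty, so class $i$ and $M_{0i}$ are empty too.

Insert Steps 2 and 3 into (10), using (13) for edges of $\mathcal C$ and (15) for edges inside a set $Z_i$. By (12), the errors in (15) total $o(n^{r-2})\sum_{v\in\bigcup Z_i}\delta'(v)$. Half of the fork term absorbs them, since $\delta(v)\ge\xi n/2$ for these vertices. As $\theta_{0i}=\theta+o(n^{r-2})$, Lemma 8 yields
$$\begin{aligned}
0\ge K_r(G)-h^*\ge{}&(1-o(1))\mu\Gamma+q+\frac c2n^{r-3}\sum_v\delta(v)\delta'(v)\\
&-\mu\sum_{uv\in\mathcal C}\bigl(\delta(u)+\delta(v)-a+o(n)\bigr),
\end{aligned}\tag{17}$$
where $\Gamma=\Gamma(m_1,\dots,m_k)$.

For $uv\in\mathcal C$, (12) and the choice of $\xi$ give $\max(x_u,x_v,\omega)\le a-\xi n+o(n)$. By Lemma 9 and (16),
$$\Gamma\ge\sum_{uv\in\mathcal C}\bigl(\delta(u)+\delta(v)-a+\xi n-o(n)\bigr).$$
Each summand is $O(n)$. So the right side of (17) is at least $\mu\xi n|\mathcal C|/2$, and hence $\mathcal C=\emptyset$.

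All remaining terms of (17) are nonnegative, so they vanish. Thus $\Gamma=0$, $q=0$, and each vertex of $V_0$ has non-neighbours in at most one large part.

**Step 5: conclusion.** There is an inner edge, say of class $i$. We claim that $m_j=0$ for every $j\ne i$.

Suppose first that this edge lies inside $Z_i$. Then (14) and (16) give $m_i\ge a-o(n)>\omega$. By Lemma 9,
$$0=\Gamma\ge\gamma(m_i,m_j)\ge\gamma(\omega,m_j)=m_j.$$

Suppose instead that it is an edge $xy$ inside $V_i$, and that $m_j>0$. Choose $v\in V_0$ with a non-neighbour in $V_j$. Then $v$ is completely joined to every other large part. Take $x,y,v$ together with one vertex from each of $r-3$ large parts other than $V_i,V_j$; this is possible because $k-2\ge r-3$. These vertices form a clique counted by $q$, contradicting $q=0$. This proves the claim.

Hence all missing pairs and inner edges lie in $V_0\cup V_i$, and this set spans $s_0s_i-m_i$ edges. Lemma 3 gives $G\in\mathcal H_1$, a contradiction. This completes the proof of Proposition 4 and of Theorem 1. ∎

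## References

[KLPS] J. Kim, H. Liu, O. Pikhurko and M. Sharifzadeh, Asymptotic structure for the clique density theorem, *Discrete Analysis* 2020:19.

[LLZ] H. Li, H. Liu and Y. Zhang, A higher-order clique density theorem, arXiv:2607.06545.

[LP] X. Liu and O. Pikhurko, A note on extremal constructions for the Erdős–Rademacher problem, arXiv:2311.18753.

[LPS] H. Liu, O. Pikhurko and K. Staden, The exact minimum number of triangles in graphs of given order and size, *Forum Math. Pi* 8 (2020); arXiv:1712.00633.

[LS1] L. Lovász and M. Simonovits, On the number of complete subgraphs of a graph, *Proc. Fifth British Combinatorial Conference (Aberdeen, 1975)*, Utilitas Mathematica, 1976.

[LS2] L. Lovász and M. Simonovits, On the number of complete subgraphs of a graph II, in *Studies in Pure Mathematics*, Birkhäuser, 1983, 459–495.

[MWZ] J. Ma, T. Wang and T. Zhu, On clique-to-clique densities, arXiv:2606.31967.

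[MY] J. Ma and L.-T. Yuan, Supersaturation beyond color-critical graphs, *Combinatorica* 45 (2025).

[N] V. Nikiforov, The number of cliques in graphs of given order and size, *Trans. Amer. Math. Soc.* 363 (2011), 1599–1618.

[PR] O. Pikhurko and A. Razborov, Asymptotic structure of graphs with the minimum number of triangles, *Combin. Probab. Comput.* 26 (2017), 138–160.

[Ra] A. Razborov, On the minimal density of triangles in graphs, *Combin. Probab. Comput.* 17 (2008), 603–618.

[Re] C. Reiher, The clique density theorem, *Ann. of Math.* 184 (2016), 683–707.
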